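\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\tM}{\widetilde M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}

\begin{document}

\title[Non-microstates free entropy dimension one]{Von Neumann algebras of non-microstates\\ free entropy dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

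\begin{abstract}
By theorems of Voiculescu, Ge, Jung and Shlyakhtenko, the modified microstates free entropy dimension is at most $1$ for all generators of a $\mathrm{II}_1$ factor that has a Cartan subalgebra, property $\Gamma$, a tensor decomposition or property (T). We prove that in each of these cases the non-microstates free entropy dimension of every generating tuple is exactly $1$. We also compute it for all generators of an amenable von Neumann algebra. In particular, finite non-microstates free entropy of two or more variables implies fullness and primeness.
\end{abstract}

\maketitle

\section{Introduction}

Voiculescu defined the non-microstates free entropy $\chi^*$ in \cite{Voi5}, by integrating the free Fisher information $\Phi^*$ along a semicircular perturbation. Let $X=(X_1,\ldots,X_n)$ be self-adjoint generators of a von Neumann algebra $M$ with a faithful normal tracial state $\tau$, and let $S=(S_1,\ldots,S_n)$ be a standard semicircular family free from $M$. The non-microstates free entropy dimension of $X$ is
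\[
\delta^*(X)=n+\limsup_{\eps\to0^+}\frac{\chi^*(X+\eps S)}{|\log\eps|}.
\]
The same formula with the microstates entropy $\chi(X+\eps S)$, or with the entropy in the presence of $S$, defines the dimensions $\delta(X)$ and $\delta_0(X)$ \cite{Voi2,Voi3}. Since $\chi\le\chi^*$ \cite{BCG}, we have
\begin{equation}\label{order}
\delta_0(X)\le\delta(X)\le\delta^*(X).
\end{equation}

Two questions have guided the study of these numbers: do they agree, and do they depend only on $M$? Aagaard \cite{Aa} tested them on the DT-operators, which generate $L(\mathbf F_2)$, and found $\delta^*=2$. The value $\delta_0=2$ was obtained in \cite{DJS}. Recent preprints give an isomorphism $L(\mathbf F_2)\cong L(\mathbf F_3)$ \cite{OA1} and a tuple with $-\infty<\chi<\chi^*$ \cite{OA2}; see also \cite{Je}. We do not use these results, but they change the problem. One has to ask for which algebras $\delta^*$ is an invariant, and the answer cannot come from a general equality of the two entropies.

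For the smallest number in (\ref{order}) much is known. Every generating tuple has $\delta_0\le1$ if $M$ has a regular diffuse amenable subalgebra or property $\Gamma$ \cite{Voi3}, if $M$ is not prime \cite{Ge}, or if $M$ has property (T) \cite{JS}. Jung \cite{Ju} computed $\delta_0$ on amenable algebras. For $\delta^*$, the upper bound of Connes and Shlyakhtenko \cite{CS} is sharp for generators of a group algebra \cite{MS}, but it gives nothing when the generators satisfy no algebraic relation. Dabrowski \cite{Da} excluded property $\Gamma$, and Dabrowski and Ioana \cite{DI} proved primeness, under the hypothesis $\Phi^*(X)<\infty$, $n\ge2$. That hypothesis provides closable derivations, as in Peterson's $L^2$-rigidity \cite{Pe}. Related results for the free Stein dimension are in \cite{CN}. We prove all the statements above for the largest number in (\ref{order}), with no condition on the generators.

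A von Neumann subalgebra $Q\subset M$ is \emph{regular} if the unitaries $u\in M$ with $uQu^*=Q$ generate $M$.

\begin{theorem}\label{main}
Let $M$ be a $\mathrm{II}_1$ factor satisfying one of the following conditions.
\begin{enumerate}[\rm(a)]
\item $M$ has property $\Gamma$.
\item $M$ is the tensor product of two $\mathrm{II}_1$ factors.
\item $M$ has property {\rm(T)} or, more generally, a regular diffuse subalgebra with the relative property {\rm(T)}.
\item $M$ has a Cartan subalgebra or, more generally, a regular diffuse amenable subalgebra.
\end{enumerate}
Then all self-adjoint generators $X=(X_1,\ldots,X_n)$ of $M$ satisfy
\[
\lim_{t\to0^+}t\,\Phi^*(X+\sqrt t\,S)=n-1\qquad\text{and}\qquad\delta^*(X)=1.
\]
\end{theorem}

For general $M$ write $M=Mz_0\oplus\bigoplus_{j\ge1}Mz_j$, where the $z_j$ are central projections, $Mz_0$ is diffuse or zero, and $Mz_j\cong M_{k_j}(\mathbb C)$ for $j\ge1$. Put
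\begin{equation}\label{beta}
\beta_0=\sum_{j\ge1}\tau(z_j)^2/k_j^2.
\end{equation}

\begin{theorem}\label{amen}
If $M$ is amenable, then all self-adjoint generators $X=(X_1,\ldots,X_n)$ of $M$ satisfy
\[
\lim_{t\to0^+}t\,\Phi^*(X+\sqrt t\,S)=n-1+\beta_0\qquad\text{and}\qquad\delta^*(X)=1-\beta_0.
\]
\end{theorem}

Thus $\delta^*$ does not depend on the generators in these algebras. The question whether the dimensions agree is also settled for them, whenever microstates exist.

\begin{corollary}\label{equal}
Suppose that $M$ is amenable, or that $M$ is as in theorem \ref{main} and embeds in an ultrapower of the hyperfinite $\mathrm{II}_1$ factor. Then $\delta_0(X)=\delta(X)=\delta^*(X)$ for every generating tuple $X$.
\end{corollary}

\begin{corollary}\label{entropy}
If $n\ge2$ and $\chi^*(X_1,\ldots,X_n)>-\infty$, then $W^*(X_1,\ldots,X_n)$ is a prime $\mathrm{II}_1$ factor with neither property $\Gamma$ nor property {\rm(T)}.
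\end{corollary}

We treat the algebras $N_\eps=W^*(X+\eps S)$ as a deformation of $M$. There are two main steps. Proposition \ref{criterion} turns rigidity of this deformation, with no rate of convergence, into the exact asymptotics of $\Phi^*$. Theorem \ref{coarse} shows that the part of $M$ missed by $N_\eps$ behaves asymptotically like a part of the coarse bimodule. The second step makes available the spectral gap method of Popa \cite{Po2} and Peterson \cite{Pe}, and the weak compactness method of Ozawa and Popa \cite{OP}, without a closable derivation on $M$. Amenable algebras have no spectral gap and are treated separately.

\section{Review on free Fisher information and bimodules}

From now on $M=W^*(X)$ and $\tM=M*W^*(S)$, with trace $\tau$. Subalgebras are unital. We write $E_M$ and $E_\eps$ for the trace-preserving conditional expectations of $\tM$ onto $M$ and $N_\eps=W^*(X+\eps S)$, and $e_M,e_\eps$ for the corresponding projections on $L^2(\tM)$. Recall that $\norm{S_i}=2$ and $\norm{S_i}_2=1$. Since $p(X+\eps S)\to p(X)$ for every non-commutative polynomial $p$,
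\begin{equation}\label{pointwise}
\lim_{\eps\to0}\norm{x-E_\eps x}_2=0,\qquad x\in L^2(M).
\end{equation}
Inner products of $n$-tuples are sums of the inner products of their entries.

\begin{definition}\cite{Voi5}
A conjugate system for a self-adjoint tuple $Y=(Y_1,\ldots,Y_n)$ is a tuple $\xi\in L^2(W^*(Y))^n$ such that
\[
\tau(\xi_iY_{j_1}\cdots Y_{j_m})=\sum_{a:\,j_a=i}\tau(Y_{j_1}\cdots Y_{j_{a-1}})\,\tau(Y_{j_{a+1}}\cdots Y_{j_m})
\]
for all $m\ge0$ and all indices. If it exists, then $\Phi^*(Y)=\norm\xi^2$. Otherwise $\Phi^*(Y)=\infty$.
\end{definition}

A conjugate system satisfies $\sum_i[Y_i,\xi_i]=0$, because the trace of this vector against a monomial is a telescoping sum; see \cite{Voi6} and \cite[Lemma 7.1]{Aa}. By \cite[Cor.~3.9]{Voi5}, the conjugate system of $X+\eps S$ is $\eps^{-1}E_\eps S$. Hence
\begin{equation}\label{fisher}
\eps^2\Phi^*(X+\eps S)=\norm{E_\eps S}^2,\qquad\sum_i[X_i+\eps S_i,E_\eps S_i]=0.
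\end{equation}
The definition of $\chi^*$ gives
\[
\chi^*(X+S)-\chi^*(X+\eps S)=\frac12\int_{\eps^2}^1\Phi^*(X+\sqrt t\,S)\,dt,
\]
which has the following consequence.

\begin{proposition}\cite[Prop.~3.5]{Aa}\label{aagaard}
If $t\,\Phi^*(X+\sqrt t\,S)$ has a limit $a$ as $t\to0^+$, then $\delta^*(X)=n-a$.
\end{proposition}

Bimodules are Hilbert spaces with commuting normal left and right actions. We write $Q^o$ for the opposite algebra and $\odot$ for the algebraic tensor product. We call a $Q$-bimodule \emph{coarse} if it embeds in a multiple of $L^2(Q)\otimes L^2(Q)$. Equivalently, the action of $Q\odot Q^o$ extends normally to $Q\vt Q^o$. If $Q$ is diffuse, a coarse bimodule has no non-zero central vector.

A vector $\eta$ in an $\tM$-bimodule is \emph{subtracial} if $\norm{y\eta}\le\norm y_2$ and $\norm{\eta y}\le\norm y_2$ for all $y\in\tM$, and \emph{tracial} if equality holds. For such $\eta$, the vectors $y\eta$ and $\eta y$ are defined by continuity for $y\in L^2(\tM)$.

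We use the Fock space model of the free product \cite{Sh1}:
\[
L^2(\tM)=\cF=\bigoplus_{k\ge0}\cF_k,\qquad\cF_k=L^2(M)\otimes\bigl(\mathbb C^n\otimes L^2(M)\bigr)^{\otimes k}.
\]
Here $M$ acts on the two outer factors. Thus $\cF_0=L^2(M)$, and $\cF\ominus\cF_0$ is a coarse $M$-bimodule. Let $(f_i)$ be the standard basis of $\mathbb C^n$ and put $\ell_i\eta=1\otimes f_i\otimes\eta$. The $\ell_i$ commute with the right action of $M$. Identifying elements of $\tM$ with their left actions, we have
\begin{equation}\label{fock}
S_i=\ell_i+\ell_i^*,\qquad e_M\ell_i=0,\qquad\ell_i^*x\ell_j=\delta_{ij}\tau(x)1\quad(x\in M).
\end{equation}
The space $\cF_1$ is the closed span of the vectors $aS_jb=a\otimes f_j\otimes b$ with $a,b\in M$.

Finally we recall two parts of Connes' theorem \cite{Co}. An amenable finite von Neumann algebra with separable predual is generated by an increasing sequence of finite dimensional subalgebras. A $\mathrm{II}_1$ factor $P\subset\mathbb B(\mathcal H)$ is amenable if some state $\psi$ on $\mathbb B(\mathcal H)$ satisfies $\psi(xZ)=\psi(Zx)$ for all $x\in P$ and $Z\in\mathbb B(\mathcal H)$.

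\section{Free entropy dimension and the basic construction}

On any $M$-bimodule put $d\eta=([X_i,\eta])_{i=1}^n$. The adjoint is $d^*(\eta_i)=\sum_i[X_i,\eta_i]$. Let $q\in M_n(M\vt M^o)$ be the range projection of the column $(X_i\otimes1-1\otimes X_i^o)_i$. On every coarse bimodule, $q$ acts as the projection onto the closure of the range of $d$. Regard $S$ as a vector of $\cF_1^n$ and define
\begin{equation}\label{gamma}
h=(1-q)S,\qquad\gamma(\eps)=\ip{S-E_\eps S}{h}.
\end{equation}
Note that $d^*h=0$.

The first lemma reduces both theorems to the statement $\gamma(\eps)\to0$. It uses commutators which are almost orthogonal to the conjugate system, as in \cite[Section 7]{Aa} and \cite{Sh2}.

\begin{lemma}\label{reduction}
As $\eps\to0$,
\[
\eps^2\Phi^*(X+\eps S)=n-1+\beta_0-\gamma(\eps)+o(1).
\]
\end{lemma}

\begin{proof}
We have $\norm{qS}^2=\sum_i(\tau\otimes\tau)(q_{ii})$. This equals the trace of the right support of the column defining $q$. The complement of that support is the projection onto the $M$-central vectors of $L^2(M)\otimes L^2(M)$. This projection is a sum of one minimal projection from each $Mz_j\otimes(Mz_j)^o$, $j\ge1$, so its trace is $\beta_0$. Therefore $\ip Sh=\norm h^2=n-1+\beta_0$.

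By (\ref{fisher}), $d^*E_\eps S=-\eps\sum_i[S_i,E_\eps S_i]\to0$. Since $E_\eps S$ is bounded and $qS$ is in the closure of the range of $d$, it follows that $\ip{E_\eps S}{qS}\to0$. Hence
\[
\norm{E_\eps S}^2=\ip{E_\eps S}{S}=\ip{E_\eps S}{h}+o(1)=\ip Sh-\gamma(\eps)+o(1).\qedhere
\]
\end{proof}

Let $\langle\tM,e_\eps\rangle$ be the basic construction for $N_\eps\subset\tM$, with its trace $\Tr(xe_\eps y)=\tau(xy)$. Let $\cL_\eps$ be its $L^2$-space. This is an $\tM$-bimodule in which $e_\eps$ is a tracial vector. In $\cL_\eps$ we have
\begin{equation}\label{basic}
[X_i,e_\eps]=-\eps[S_i,e_\eps],\qquad\norm{ue_\eps u^*-e_\eps}=\sqrt2\,\norm{u-E_\eps u}_2
\end{equation}
for every unitary $u\in\tM$.

\begin{proposition}\label{criterion}
For every $\eps>0$ and every $T\in\cL_\eps$,
\[
|\gamma(\eps)|\le n\Bigl(4\norm{T-e_\eps}+\eps^{-1}\max_i\norm{[X_i,T]}\Bigr).
\]
\end{proposition}

\begin{proof}
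Write $e=e_\eps$ and let $k\in\tM^n$. By (\ref{basic}) and the Leibniz rule,
\[
-\eps\sum_i\ip{[S_i,e]}{k_iT}=\sum_i\ip{e}{[X_i,k_iT]}
=\ip{e}{(d^*k)T}+\sum_i\ip{e}{k_i[X_i,T]}.
\]
Since $e$ is tracial, the right-hand side has modulus at most
\[
\norm{d^*k}_2\norm T+\sum_i\norm{k_i}_2\norm{[X_i,T]}.
\]
Traciality also gives $\norm{k_i^*[S_i,e]}\le4\norm{k_i}_2$, and
\[
\ip{[S_i,e]}{k_ie}=\tau(k_i^*S_i)-\tau(E_\eps(k_i^*)S_i)=\ip{S_i-E_\eps S_i}{k_i}.
\]
Combining these facts,
\[
|\ip{S-E_\eps S}{k}|\le\sum_i\norm{k_i}_2\bigl(4\norm{T-e}+\eps^{-1}\norm{[X_i,T]}\bigr)+\eps^{-1}\norm{d^*k}_2\norm T.
\]
Keep $\eps$ and $T$ fixed and let $k\to h$ in $L^2(\tM)^n$. The last term tends to $0$, and $\sum_i\norm{h_i}_2\le n$.
\end{proof}

A regular subalgebra provides a natural choice of $T$. We use the decomposition of a bimodule into a coarse and a singular part, which also plays a role in the microstates theory \cite{Voi3,Ha}. Let $Q\subset M$ be diffuse and regular. Let $\cL_\eps^c$ be the largest coarse $Q$-sub-bimodule of $\cL_\eps$, and let $\Pi_\eps$ be the projection onto its orthogonal complement. Then $\Pi_\eps$ fixes all $Q$-central vectors.

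If a unitary $u\in M$ normalizes $Q$, then $u\cL_\eps^c$ and $\cL_\eps^cu$ are again coarse $Q$-sub-bimodules. By regularity, $\Pi_\eps$ commutes with both actions of $M$. Thus $[X_i,\Pi_\eps e_\eps]=-\eps\Pi_\eps[S_i,e_\eps]$, and proposition \ref{criterion} gives
\begin{equation}\label{regular}
|\gamma(\eps)|\le n\Bigl(4\norm{(1-\Pi_\eps)e_\eps}+\max_i\norm{\Pi_\eps[S_i,e_\eps]}\Bigr).
\end{equation}

\begin{corollary}\label{uniform}
Let $Q\subset M$ be diffuse and regular. If $\norm{u-E_\eps u}_2\to0$ uniformly over the unitaries $u\in Q$, then $\gamma(\eps)\to0$.
\end{corollary}

\begin{proof}
Put $\theta=\sup_u\norm{ue_\eps u^*-e_\eps}$, which tends to $0$ by (\ref{basic}). As in \cite{Ch}, let $T$ be the vector of least norm in the closed convex hull of the vectors $ue_\eps u^*$. It is $Q$-central and subtracial, and $\norm{T-e_\eps}\le\theta$. Since $\Pi_\eps T=T$, we get $\norm{(1-\Pi_\eps)e_\eps}\le\theta$.

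The map $k\mapsto[k,T]$ from $\cF_1$ to $\cL_\eps$ is bounded and $Q$-bimodular. As $\cF_1$ is coarse over $Q$, polar decomposition shows that its range lies in $\cL_\eps^c$. Hence
\[
\norm{\Pi_\eps[S_i,e_\eps]}=\norm{\Pi_\eps[S_i,e_\eps-T]}\le4\theta,
\]
and (\ref{regular}) gives $|\gamma(\eps)|\le8n\theta$.
\end{proof}

\section{Properties of semicircular perturbations}

The aim of this section is to improve (\ref{pointwise}) to uniform convergence on almost invariant vectors. We first replace $X+\eps S$ by the tuple $X+\eps\ell=(X_i+\eps\ell_i)_i$, which is triangular on the Fock space.

\begin{lemma}\label{wick}
For $\eps>0$, as $p$ ranges over all non-commutative polynomials, the vectors $p(X+\eps\ell)1$ and the vectors $p(X+\eps S)1$ form the same subspace of $\cF$. Consequently $L^2(N_\eps)$ is invariant under each $X_i+\eps\ell_i$, and $e_ML^2(N_\eps)$ is dense in $L^2(M)$.
\end{lemma}

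\begin{proof}
Put $Z=X+\eps\ell$ and $\mathcal P_m=\{p(Z)1:\deg p\le m\}$. Expanding a monomial according to its leftmost creation operator and using (\ref{fock}), we find
\[
\ell_i^*Z_{j_1}\cdots Z_{j_m}1=\eps\sum_{a:\,j_a=i}\tau(X_{j_1}\cdots X_{j_{a-1}})\,Z_{j_{a+1}}\cdots Z_{j_m}1.
\]
So $\ell_i^*\mathcal P_m\subset\mathcal P_m$. Since $X_i+\eps S_i=Z_i+\eps\ell_i^*$,
\[
\mathcal P_{m+1}=\mathcal P_m+\sum_iZ_i\mathcal P_m=\mathcal P_m+\sum_i(X_i+\eps S_i)\mathcal P_m.
\]
The first assertion follows by induction. The others follow from it, because $e_Mp(Z)1=p(X)$.
\end{proof}

Polynomials in $X$ need not detect the non-amenability of $M$ in operator norm. We therefore need triangular operators for a larger class of elements.

\begin{lemma}\label{lift}
Let $0<\eps\le\rho/2$, let $y\in N_\rho$, and let $L\in\mathbb B(\cF)$ be left or right multiplication by $E_My$. There is $A\in\mathbb B(\cF)$ such that
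\[
AL^2(N_\eps)\subset L^2(N_\eps),\qquad e_MA=Le_M,\qquad\norm{A-L}\le2\norm y\,\eps/\rho.
\]
\end{lemma}

\begin{proof}
The involution of $L^2(\tM)$ commutes with $e_M$ and $e_\eps$ and exchanges the two actions. So it suffices to treat left multiplication.

Suppose first that $y$ is a polynomial in $X+\rho S$. By lemma \ref{wick}, $y=p(X+\rho\ell)1$ for some polynomial $p$. Then $E_My=p(X)$, and $A=p(X+\eps\ell)$ has the first two properties. Write $p(X+s\ell)=\sum_ks^kA_k$. Here $A_0=p(X)$, and $A_k$ is a linear combination of words $x_0\ell_{i_1}x_1\cdots\ell_{i_k}x_k$ with $x_j\in M$.

By (\ref{fock}) we have $A_k^*A_k\in M$, so $\norm{A_k}=\norm{A_ke_M}$. For $x\in M$, the vector $\rho^kA_kx$ is the $\cF_k$-component of $p(X+\rho\ell)x=yx$. Hence $\rho^k\norm{A_k}\le\norm y$, and
\[
\norm{A-L}\le\norm y\sum_{k\ge1}(\eps/\rho)^k\le2\norm y\,\eps/\rho.
\]

By Kaplansky's density theorem, a general $y\in N_\rho$ is a strong limit of polynomials in $X+\rho S$ of norm at most $\norm y$. Any weak operator cluster point of the corresponding operators $A$ has all three properties.
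\end{proof}

Let $\cK$ be an auxiliary Hilbert space. We write $e_M,e_\eps$ also for their amplifications to $\cF\otimes\cK$. The algebra $M\odot M^o\odot\mathbb B(\cK)$ acts on $\cF\otimes\cK$. Its minimal tensor norm, which is its operator norm on $L^2(M)\otimes L^2(M)\otimes\cK$, is denoted by $\norm\cdot_{\min}$.

For a vector in $L^2(B)\otimes\cK$, where $B\subset\tM$ is a von Neumann subalgebra, subtraciality need only be checked on elements of $B$. In particular, if $\eta\in\cF\otimes\cK$ is subtracial, then so is $e_\eps\eta$.

\begin{theorem}\label{coarse}
For every $K\in M\odot M^o\odot\mathbb B(\cK)$,
\[
\limsup_{\eps\to0}\ \sup_\eta\norm{K(1-e_\eps)\eta}\le\norm K_{\min},
\]
where the supremum is over all subtracial $\eta\in\cF\otimes\cK$.
\end{theorem}

\begin{proof}
Write $K=\sum_jx_j\otimes y_j^o\otimes v_j$. Fix $\rho>0$, and let $\phi_\rho=E_ME_\rho|_M$ and
\[
K_\rho=\sum_j\phi_\rho(x_j)\otimes\phi_\rho(y_j)^o\otimes v_j.
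\]
The map $\phi_\rho$ is unital and completely positive, so $\norm{K_\rho}_{\min}\le\norm K_{\min}$. Consider $H=K_\rho^*K_\rho$ as an operator on $\cF\otimes\cK$. It commutes with $e_M$. Since $\cF\ominus\cF_0$ is coarse,
\[
\norm{H(1-e_M)}\le a:=\norm K_{\min}^2.
\]

Now $H$ is a finite sum of products of operators on $\cK$ and of left and right multiplications by elements of $E_M(N_\rho)$. Replace each multiplication by the operator from lemma \ref{lift}. This produces an operator $H+B_\eps$ which leaves $L^2(N_\eps)\otimes\cK$ invariant, with $e_MB_\eps=0$ and $\norm{B_\eps}\to0$ as $\eps\to0$.

Fix $s>0$. By the density statement in lemma \ref{wick}, theorem \ref{triangular} of the appendix applies as soon as $\norm{B_\eps}\le s$. It gives
\[
\norm{(1-e_\eps)1_{[a+4s,\infty)}(H)}\le s^{-1}\norm{B_\eps},
\]
and therefore
\[
\norm{K_\rho(1-e_\eps)}^2=\norm{(1-e_\eps)H(1-e_\eps)}\le a+4s+\norm H\,s^{-2}\norm{B_\eps}^2.
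\]
Letting first $\eps$ and then $s$ tend to $0$, we get
\[
\limsup_{\eps\to0}\norm{K_\rho(1-e_\eps)}\le\norm K_{\min}.
\]

If $\eta$ is subtracial, then $(1-e_\eps)\eta$ is a difference of two subtracial vectors. Hence $\norm{(K-K_\rho)(1-e_\eps)\eta}$ is at most
\[
2\sum_j\norm{v_j}\bigl(\norm{x_j-\phi_\rho(x_j)}_2\norm{y_j}+\norm{x_j}\norm{y_j-\phi_\rho(y_j)}_2\bigr).
\]
This bound is independent of $\eps$ and $\eta$, and it tends to $0$ with $\rho$ by (\ref{pointwise}).
\end{proof}

The passage from theorem \ref{coarse} to uniform convergence is the hypertrace argument of \cite{OP}.

\begin{corollary}\label{gap}
Let $\mathcal G$ be a group of unitaries of $M$ which generates a non-amenable subfactor. Let $\sigma$ be a unitary representation of $\mathcal G$ on $\cK$, and put $W_u=u\otimes(u^*)^o\otimes\sigma(u)$. Suppose that $(\eta_k)$ is a sequence of subtracial vectors in $L^2(M)\otimes\cK$ with $\norm{W_u\eta_k-\eta_k}\to0$ for every $u\in\mathcal G$. Then
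\[
\lim_{\eps\to0}\ \sup_k\norm{(1-e_\eps)\eta_k}=0.
\]
\end{corollary}

\begin{proof}
Otherwise there are $c>0$, $\eps_j\to0$ and indices $k_j$ such that the vectors $\zeta_j=(1-e_{\eps_j})\eta_{k_j}$ satisfy $c\le\norm{\zeta_j}\le1$. By (\ref{pointwise}), $k_j\to\infty$.

Replacing $u$ by $E_\eps u$ in the first two factors of $W_u$ gives an operator which commutes with $e_\eps$. On a subtracial vector it differs from $W_u$ by at most $2\norm{u-E_\eps u}_2$. Thus $\norm{[W_u,e_\eps]\eta_k}\le4\norm{u-E_\eps u}_2$, and
\begin{equation}\label{invariant}
\norm{W_u\zeta_j-\zeta_j}\to0,\qquad u\in\mathcal G.
\end{equation}

Define $\psi(K)=\lim_j\ip{K\zeta_j}{\zeta_j}$ along a free ultrafilter. This is a positive functional on $M\odot M^o\odot\mathbb B(\cK)$ with $\psi(1)\ge c^2$. By theorem \ref{coarse} it is bounded for the minimal norm, so it extends to a positive functional on $\mathbb B(L^2(M)\otimes L^2(M)\otimes\cK)$. By (\ref{invariant}) we have $\psi((W_u-1)^*(W_u-1))=0$, so the extension is invariant under conjugation by $W_u$.

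Put $\psi_0(Z)=\psi(Z\otimes1\otimes1)$ for $Z\in\mathbb B(L^2(M))$. Then $\psi_0(xZ)=\psi_0(Zx)$ for $x$ in the linear span of $\mathcal G$. Subtraciality gives $\psi_0\le4\tau$ on $M$. By the Cauchy--Schwarz inequality, both sides of the identity are therefore $\norm\cdot_2$-continuous in $x\in M$. So the identity holds for all $x\in\mathcal G''$, and $\mathcal G''$ is amenable. This is a contradiction.
\end{proof}

\section{$\delta^*$ for an amenable von Neumann algebra}

In this section $M$ is amenable and $0<\eps\le1$. The symbol $\approx$ means that the difference of the two sides tends to $0$ in norm as $\eps\to0$.

Choose a finite dimensional subalgebra $B\subset M$ with $\norm{X_i-E_BX_i}_2\le\eps^2/2$ for all $i$. The $B$-bimodule $L^2(B)$ embeds in $L^2(B)\otimes L^2(B)$. The image of $1$ is a vector
\[
\xi\in L^2(M)\otimes L^2(M)\subset\cF\otimes\cF
\]
which is tracial for $\tM$ and satisfies $\norm{[X_i,\xi]}\le\eps^2$.

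As a left or right $N_\eps$-module, $\cF$ embeds in a countable multiple of $L^2(N_\eps)$. So there is an $N_\eps$-bimodular isometry
\[
V:\cF\otimes\cF\to L^2(N_\eps)\otimes\ell^2(\mathbb N)\otimes L^2(N_\eps)\subset\mathcal C:=\cF\otimes\ell^2(\mathbb N)\otimes\cF.
\]
We regard $\mathcal C$ as an $\tM$-bimodule through its outer factors, and we put $\eta=V\xi$. This vector depends on $\eps$. It is tracial for $N_\eps$, and hence for $\tM$, because its outer factors lie in $L^2(N_\eps)$. We have
\begin{equation}\label{transfer}
[X_i,\eta]+\eps[S_i,\eta]=V[X_i,\xi]+\eps V[S_i,\xi].
\end{equation}
In particular $\norm{[X_i,\eta]}\le5\eps$. The Leibniz rule and traciality then give
\begin{equation}\label{central}
x\eta\approx\eta x,\qquad x\in M.
\end{equation}

\begin{lemma}\label{identity}
Write $h\eta=(h_i\eta)_i\in\mathcal C^n$. Then
\[
\gamma(\eps)=\sum_i\ip{\eta S_i}{h_i\eta}-\eps^{-1}\ip{d\eta}{h\eta}+O(\eps).
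\]
\end{lemma}

\begin{proof}
Take the inner product of (\ref{transfer}) with $h_i\eta$. The left-hand side gives
\[
\ip{[X_i,\eta]}{h_i\eta}+\eps\ip{S_i}{h_i}-\eps\ip{\eta S_i}{h_i\eta}.
\]
On the right-hand side we may replace $h_i\eta$ by its projection $(E_\eps h_i)\eta=V((E_\eps h_i)\xi)$. The vector $\xi S_i\in\cF\otimes\cF_1$ is orthogonal to $(E_\eps h_i)\xi\in\cF\otimes\cF_0$. So the right-hand side gives $\eps\ip{S_i}{E_\eps h_i}+O(\eps^2)$. Sum over $i$ and divide by $\eps$.
\end{proof}

Let $\ell_j$ act on the first factor of $\mathcal C$, where it commutes with the right action of $\tM$. By (\ref{fock}) and traciality, the formula
\[
\Lambda(aS_jb)=a(\ell_j\eta)b,\qquad a,b\in M,
\]
defines an $M$-bimodular isometry $\Lambda:\cF_1\to\mathcal C$. Both bimodules are coarse, so $\Lambda$ intertwines the actions of $M\vt M^o$. Recall that $Mz_0$ is the diffuse part of $M$.

\begin{lemma}\label{diffuse}
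We have $\ell_j^*x\eta\approx0$ for $x\in Mz_0$, and $k\eta\approx\Lambda k$ for $k\in\cF_1z_0$.
\end{lemma}

\begin{proof}
Assume $z_0\ne0$ and choose a unitary $w$ of $Mz_0$ with $\tau(w^m)=0$ for $m\ne0$. By (\ref{fock}), the contractions $(w^*)^m\ell_j$, $m\ge1$, have mutually orthogonal ranges. Hence $\sum_{m\ge1}\norm{\ell_j^*w^m\eta}^2\le1$. On the other hand, for every $m$, (\ref{central}) gives
\[
\norm{\ell_j^*w^m\eta}\approx\norm{(\ell_j^*z_0\eta)w^m}=\norm{(\ell_j^*z_0\eta)z_0}\approx\norm{\ell_j^*z_0\eta}.
\]
So $\ell_j^*z_0\eta\approx0$, and $\ell_j^*x\eta\approx(\ell_j^*z_0\eta)x\approx0$ for $x\in Mz_0$.

For $a\in M$ and $b\in Mz_0$ we now have
\[
aS_jb\,\eta=a\ell_jb\eta+a\ell_j^*b\eta\approx a(\ell_j\eta)b.
\]
The maps $k\mapsto k\eta$ and $\Lambda$ are isometries, so the second assertion follows by density.
\end{proof}

\begin{lemma}\label{vanish}
For $k\in\cF_1$ and $c\in M\vt M^o$,
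\begin{enumerate}[\rm(i)]
\item $c(k\eta)\approx(ck)\eta$;
\item $\ip{\eta S_i}{k\eta}\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By density we may take $k=aS_jb$, where each of $a,b$ belongs to one of the summands $Mz_0,Mz_1,\ldots$ of $M$.

(i) If $b\in Mz_0$, then $k$ and $ck$ belong to $\cF_1z_0$. Lemma \ref{diffuse} gives
\[
c(k\eta)\approx c\Lambda k=\Lambda(ck)\approx(ck)\eta.
\]
Otherwise $k=kz$ for a central projection $z$ with $Mz$ finite dimensional. Then $c(1\otimes z^o)$ is a finite sum $\sum_mx_m\otimes y_m^o$, and (\ref{central}) gives
\[
c(k\eta)\approx c(k\eta z)=\sum_mx_mk\eta y_m\approx\sum_mx_mky_m\eta=(ck)\eta.
\]

(ii) If $a,b\in Mz_0$, then by lemma \ref{diffuse}
\[
\ip{\eta S_i}{k\eta}\approx\ip{\eta S_i}{a(\ell_j\eta)b}=\ip{(\ell_j^*a^*\eta)S_i}{\eta b}\approx0.
\]
Otherwise $k=zk$ or $k=kz$, with $z$ central and $Mz$ finite dimensional. Projecting the outer factors onto $L^2(N_\eps)$ and using $V$, we get
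\[
\ip{\eta S_i}{k\eta}=\ip{\eta\,E_\eps S_i}{(E_\eps k)\eta}=\ip{\xi\,E_\eps S_i}{(E_\eps k)\xi}.
\]
Since $\xi\,E_\eps S_i\in\cF_0\otimes\cF$, the modulus of this number is at most $\norm{E_ME_\eps k}_2$. As $k$ is bounded and $E_\eps z\approx z$, we have $E_ME_\eps k\approx zE_ME_\eps k$. By (\ref{pointwise}), $E_ME_\eps k$ tends weakly to $E_Mk=0$. Its component in the finite dimensional space $Mz$ therefore tends to $0$ in norm.
\end{proof}

\begin{proof}[Proof of theorem \ref{amen}]
The first sum in lemma \ref{identity} tends to $0$ by lemma \ref{vanish}(ii). Since $q\,d\eta=d\eta$, the second term has modulus at most $5\sqrt n\,\norm{q(h\eta)}$. Lemma \ref{vanish}(i), applied to the entries of $q$, gives $q(h\eta)\approx(qh)\eta=0$. Hence $\gamma(\eps)\to0$, and the theorem follows from lemma \ref{reduction} and proposition \ref{aagaard}.
\end{proof}

\section{$\delta^*$ for a non-amenable factor}

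In this section $M$ is a non-amenable $\mathrm{II}_1$ factor. We show that $\gamma(\eps)\to0$ in each of the four cases of theorem \ref{main}.

\begin{proposition}\label{propGamma}
If $M$ has property $\Gamma$, then $\gamma(\eps)\to0$.
\end{proposition}

\begin{proof}
Choose unitaries $w_k\in M$ of trace zero with $\norm{[w_k,x]}_2\to0$ for all $x\in M$. Since $M$ is a factor, $w_k\to0$ weakly. By corollary \ref{gap}, with $\cK=\mathbb C$, and by (\ref{basic}),
\[
\theta(\eps):=\sup_k\norm{w_ke_\eps w_k^*-e_\eps}\to0.
\]
Fix $\eps$ and let $T$ be a weak cluster point of $T_k=w_ke_\eps w_k^*$ in $\cL_\eps$. Then $\norm{T-e_\eps}\le\theta(\eps)$. As $k\to\infty$,
\[
[X_i,T_k]=w_k[X_i,e_\eps]w_k^*+o(1)=-\eps[w_kS_iw_k^*,T_k]+o(1).
\]
The last commutator is within $4\theta(\eps)$ of $[w_kS_iw_k^*,e_\eps]$. This tends weakly to $0$, because $w_kS_iw_k^*=w_k\otimes f_i\otimes w_k^*$ tends weakly to $0$ in $\cF$ and the map $y\mapsto[y,e_\eps]$ is bounded from $\cF$ to $\cL_\eps$. Thus $\norm{[X_i,T]}\le4\eps\theta(\eps)$. Proposition \ref{criterion} gives $|\gamma(\eps)|\le8n\theta(\eps)$.
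\end{proof}

An inclusion $Q\subset M$ with the relative property (T) has the following property \cite[Section 4]{Po1}. If trace-preserving unital completely positive maps on $M$ converge pointwise to the identity in $\norm\cdot_2$, then they converge uniformly on the unit ball of $Q$. If $M$ has property (T) in the sense of \cite{CJ}, this holds with $Q=M$.

\begin{proposition}\label{propT}
In cases {\rm(b)} and {\rm(c)} of theorem \ref{main}, $\gamma(\eps)\to0$.
\end{proposition}

\begin{proof}
If $M=P\vt Q$, then one of the two factors, say $P$, is non-amenable. Apply corollary \ref{gap} to the unitary group of $P$, with $\cK=\mathbb C$ and with $(\eta_k)$ a $\norm\cdot_2$-dense sequence of unitaries of $Q$. It shows that $E_\eps$ converges to the identity uniformly on the unitaries of $Q$. Since $Q$ is diffuse and regular, corollary \ref{uniform} applies.

In case (c), the maps $E_ME_\eps$ converge to the identity uniformly on the unit ball of the given subalgebra, by (\ref{pointwise}). As $\norm{u-E_\eps u}_2^2=\ip{u-E_ME_\eps u}{u}$ for $u\in M$, corollary \ref{uniform} applies again.
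\end{proof}

For the remaining case let $Q\subset M$ be diffuse, regular and amenable, and let $\Pi_\eps$ be as in (\ref{regular}). The next lemma says that multiplication by a free semicircular element carries the singular part of $\cL_\eps$ into the coarse part.

\begin{lemma}\label{singular}
If $T\in\Pi_\eps\cL_\eps$, then $\Pi_\eps(S_iT)=\Pi_\eps(TS_i)=0$.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat left multiplication. Let $\pi$ be the representation of $\tM\odot Q^o$ on $\cL_\eps$. It is contractive for the minimal norm. Indeed, this is clear on $\tM\odot B^o$ for finite dimensional $B\subset Q$, and $\pi(c)$ is a strong limit of operators $\pi((\id\otimes E_{B^o})c)$.

The representation of $Q\odot Q^o$ on $\Pi_\eps\cL_\eps$ is disjoint from every coarse representation. Hence $\Pi_\eps\oplus0$ lies in the von Neumann algebra generated by $Q\odot Q^o$ on $\cL_\eps\oplus(L^2(Q)\otimes L^2(Q))$. By Kaplansky's theorem there is a net $c_\alpha\in Q\odot Q^o$ such that
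\[
\norm{c_\alpha}_{\min}\le1,\qquad\pi(c_\alpha)\to\Pi_\eps\text{ strongly},\qquad(\tau\otimes\tau)(c_\alpha c_\alpha^*)\to0.
\]

Fix $s>0$ and put
\[
b_\alpha=(\tau\otimes\id)(c_\alpha c_\alpha^*),\qquad p_\alpha=1_{[0,s^2]}(b_\alpha),\qquad c_\alpha'=(1\otimes p_\alpha)c_\alpha.
\]
Then $\tau(p_\alpha)\to1$. The right action is normal, so $\pi(c_\alpha')\to\Pi_\eps$ strongly. In $\mathbb B(\cF)\otimes_{\min}Q^o$, relation (\ref{fock}) gives
\[
\norm{(\ell_i^*\otimes1)c_\alpha'}^2=\norm{(\ell_i^*\otimes1)c_\alpha'(c_\alpha')^*(\ell_i\otimes1)}=\norm{p_\alpha b_\alpha p_\alpha}\le s^2.
\]
Since $S_i=\ell_i+\ell_i^*$, it follows that $\norm{(c_\alpha')^*(S_i\otimes1)c_\alpha'}_{\min}\le2s$. Applying $\pi$ and passing to the weak limit, we get $\norm{\Pi_\eps\pi(S_i\otimes1)\Pi_\eps}\le2s$. As $s$ was arbitrary, the lemma follows.
\end{proof}

\begin{proposition}\label{propCartan}
In case {\rm(d)} of theorem \ref{main}, $\gamma(\eps)\to0$.
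\end{proposition}

\begin{proof}
Put $\xi_\eps=(1-\Pi_\eps)e_\eps$. By lemma \ref{singular}, $\Pi_\eps[S_i,e_\eps]=\Pi_\eps[S_i,\xi_\eps]$. So (\ref{regular}) gives $|\gamma(\eps)|\le8n\norm{\xi_\eps}$, and we are done if $\norm{\xi_\eps}\to0$.

Assume therefore that $\norm{\xi_{\eps_k}}\ge c>0$ for a sequence $\eps_k\to0$, and write $\xi_k=\xi_{\eps_k}$. We will turn these vectors into witnesses of weak compactness in the sense of \cite{OP}, and then verify the hypothesis of corollary \ref{uniform}. Since $\Pi_\eps$ is $M$-bimodular, for $x\in M$ we have
\begin{equation}\label{xik}
\norm{x\xi_k}\le\norm x_2,\qquad\norm{[x,\xi_k]}\le2\norm{x-E_{\eps_k}x}_2\to0.
\end{equation}

The vector $\xi_k$ lies in a coarse $Q$-bimodule. Thus $\omega_k(a\otimes b^o)=\ip{a\xi_kb}{\xi_k}$ defines a normal positive functional on $Q\vt Q^o$. Let $\eta_k\in L^2(Q\vt Q^o)$ be the positive square root of its density. We regard $\eta_k$ as a vector of $L^2(M)\otimes\cK$, where $\cK=L^2(Q^o)$.

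For $y\in\tM$ we have $\norm{y\eta_k}^2=\ip{E_Q(y^*y)\xi_k}{\xi_k}$. As $\eta_k$ is self-adjoint, (\ref{xik}) shows that it is subtracial. By (\ref{xik}) again, every weak$^*$ cluster point of the functionals $x\mapsto\ip{x\xi_k}{\xi_k}$ is a trace on the factor $M$, of total mass at least $c^2$. Hence
\begin{equation}\label{lower}
\liminf_k\norm{y\eta_k}\ge c\norm y_2,\qquad y\in\tM.
\end{equation}
Moreover, for $a\in Q$,
\begin{equation}\label{diagonal}
\norm{a\eta_k-(1\otimes a^o)\eta_k}=\norm{[a,\xi_k]}\to0,
\end{equation}
where $a^o$ acts on $\cK$.

Let $\mathcal G$ be the normalizer of $Q$ in $M$. For $u\in\mathcal G$ let $\sigma(u)$ be the unitary $b^o\mapsto(ubu^*)^o$ of $\cK$. On $L^2(Q)\otimes\cK$, the operator $W_u$ of corollary \ref{gap} implements the automorphism $\alpha_u(a\otimes b^o)=uau^*\otimes(ubu^*)^o$. The functional $\omega_k\circ\alpha_u$ is the vector functional of $u^*\xi_ku$. The Powers--St{\o}rmer inequality therefore gives
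\[
\norm{W_u\eta_k-\eta_k}^2\le\norm{\omega_k\circ\alpha_u-\omega_k}\le2\norm{u^*\xi_ku-\xi_k}\to0.
\]
Since $\mathcal G''=M$, corollary \ref{gap} shows that
\[
\theta(\eps):=\sup_k\norm{(1-e_\eps)\eta_k}\to0.
\]

Fix $\eps$ and a unitary $a\in Q$, and put $y=a-E_\eps a$. Then $\norm y\le2$ and $ye_\eps=(1-e_\eps)ae_\eps$. Thus
\[
\norm{y\eta_k}\le\norm{(1-e_\eps)ae_\eps\eta_k}+2\theta(\eps)\le\norm{(1-e_\eps)a\eta_k}+3\theta(\eps).
\]
As $1\otimes a^o$ commutes with $e_\eps$, (\ref{diagonal}) gives $\limsup_k\norm{y\eta_k}\le4\theta(\eps)$. By (\ref{lower}), $\norm{a-E_\eps a}_2\le4\theta(\eps)/c$. This bound does not depend on $a$, so corollary \ref{uniform} applies.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
For a $\mathrm{II}_1$ factor $\beta_0=0$. The amenable case is contained in theorem \ref{amen}. Otherwise $\gamma(\eps)\to0$ by propositions \ref{propGamma}, \ref{propT} and \ref{propCartan}. Lemma \ref{reduction} and proposition \ref{aagaard} finish the proof.
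\end{proof}

\begin{proof}[Proof of corollary \ref{equal}]
Jung \cite{Ju} proved that $\delta_0(X)=1-\beta_0$ if $W^*(X)$ is amenable, and that $\delta_0(X)\ge1$ if $W^*(X)$ is diffuse and embeds in an ultrapower of the hyperfinite $\mathrm{II}_1$ factor. Combine this with (\ref{order}) and the two theorems.
\end{proof}

\begin{proof}[Proof of corollary \ref{entropy}]
By \cite{Da}, $W^*(X)$ is a factor. Since $\chi^*(X+\eps S)\ge\chi^*(X)>-\infty$, we have $\delta^*(X)=n\ge2$. Theorem \ref{amen} shows that the factor is infinite dimensional, and theorem \ref{main} excludes conditions (a), (b) and (c).
\end{proof}

\appendix
\section{Invariant subspaces of triangular perturbations}

We prove the operator theoretic result used in theorem \ref{coarse}. Its density hypothesis is only qualitative, but the estimate it gives is uniform.

\begin{theorem}\label{triangular}
Let $H\ge0$ be a bounded operator on a Hilbert space $\mathcal E$, commuting with a projection $p$. Let $a\ge\norm{H(1-p)}$ and $s>0$. Let $B$ be an operator with $pB=0$ and $\norm B\le s$. Suppose that $\mathcal V\subset\mathcal E$ is a closed subspace, invariant under $H+B$, such that $p\mathcal V$ is dense in $p\mathcal E$. Then
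\[
\dist(x,\mathcal V)\le s^{-1}\norm B\,\norm x\qquad\text{for all }x\in1_{[a+4s,\infty)}(H)\mathcal E.
\]
\end{theorem}

\begin{proof}
Put $G=H+B$ and $f=1_{[a+2s,\infty)}(H)$. Then $f\le p$, so $pG=Hp$ and $fG=Hf$. Thus $G$ leaves $(1-p)\mathcal E$ and $(1-f)\mathcal E$ invariant. Its restrictions to these subspaces have norm at most $a+s$ and $a+3s$, respectively. Define $\Theta:f\mathcal E\to(1-p)\mathcal E$ by
\[
\Theta=\sum_{j\ge0}G^jB\,(H|_{f\mathcal E})^{-j-1}.
\]
The series converges in norm, and
\[
\norm\Theta\le\norm B\sum_{j\ge0}\frac{(a+s)^j}{(a+2s)^{j+1}}=s^{-1}\norm B.
\]
On $f\mathcal E$ we have $\Theta H-G\Theta=B$, that is,
\begin{equation}\label{intertwine}
G(1+\Theta)=(1+\Theta)H.
\end{equation}

Let $\Omega\subset\mathbb C$ be the union of the closed disc of radius $a+3s$ about $0$ and the interval $[0,\norm H+a+4s]$. Choose $\varphi\in C(\Omega)$ which vanishes on the disc and equals $1$ at all points $t\ge a+4s$ of the interval. The complement of $\Omega$ is connected and $\varphi$ is holomorphic on its interior. By Mergelyan's theorem, $\varphi$ is a uniform limit on $\Omega$ of polynomials $\varphi_m$.

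Any $v\in\mathcal V$ can be written as $v=(1+\Theta)fv+v'$ with $v'\in(1-f)\mathcal E$. Von Neumann's inequality on $(1-f)\mathcal E$ gives $\varphi_m(G)v'\to0$. By (\ref{intertwine}),
\[
\varphi_m(G)v=(1+\Theta)\varphi_m(H)fv+\varphi_m(G)v'\longrightarrow(1+\Theta)\varphi(H)v.
\]
The limit belongs to $\mathcal V$. Since $\varphi(H)=\varphi(H)p$ and $p\mathcal V$ is dense in $p\mathcal E$, the whole range of $(1+\Theta)\varphi(H)$ lies in $\mathcal V$. For $x$ as in the statement we have $\varphi(H)x=x$. Hence $x+\Theta x\in\mathcal V$, and $\dist(x,\mathcal V)\le\norm{\Theta x}$.
\end{proof}

\end{document}
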